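\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{example}[theo]{Example}
\numberwithin{equation}{section}

\newcommand{\fX}{\mathfrak X}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\bR}{\mathbf R}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Perf}{\operatorname{Perf}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Spf}{\operatorname{Spf}}
\newcommand{\holim}{\operatorname{holim}}
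\newcommand{\hocolim}{\operatorname{hocolim}}

\title[Categorical resolutions and algebraization]
{Categorical resolutions and algebraization of formal schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Efimov showed that the formal completion of a scheme is a special case of Kontsevich's completion of a category along a subcategory. We solve the inverse problem of deciding which formal schemes occur as germs of smooth noncommutative spaces.

Let $\fX$ be a Noetherian formal scheme with proper reduction over an algebraically closed field, with arbitrary singularities. We prove that its category of torsion perfect complexes has a categorical resolution if and only if $\fX$ is the completion of an algebraic space of finite type which is separated along the centre. In characteristic zero the resolution can then be chosen proper. In particular, a complete local ring is algebraizable if and only if the derived endomorphism algebra of its Koszul complex has a categorical resolution.
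\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Following an idea of Kontsevich, Efimov \cite{Ef1} defined the formal completion of a derived category $D(A)$ along a thick subcategory $\cT$. He proved that for a Noetherian scheme, and the complexes supported on a closed subscheme, it gives back the usual completion; see also \cite{PSY}. In this picture a formal germ is represented by its category $\cT$ of torsion objects, and an ambient space for the germ is a category containing $\cT$.

A basic question about a formal scheme is whether it has an algebraic ambient space. A priori it is much weaker to ask for a smooth noncommutative one. We show that the two questions have the same answer.

Let $k$ be an algebraically closed field. Let $\fX$ be a Noetherian formal $k$-scheme whose underlying reduced scheme is proper over $k$. Denote by $\cT(\fX)$ the DG category of perfect complexes on $\fX$ with torsion cohomology. It is a proper DG category. If $\fX=\widehat X_Y$, then $\cT(\fX)=\Perf_Y(X)$.

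\begin{defi}\label{def_res}
A categorical resolution of a proper DG category $\cT$ is a smooth DG algebra $A$ together with a full and faithful functor $i:\cT\to D(A)$, such that all the modules $i(E)$ have finite-dimensional total cohomology. The resolution is called proper if $A$ is proper.
\end{defi}

Thus a proper resolution is just an embedding into a smooth and proper DG category. In general, smoothness is the only finiteness condition imposed on $A$.

We say that an algebraic space $X$ is \emph{separated along} a closed subspace $Y$ if its diagonal is an immersion, and the closure of the diagonal meets $Y\times Y$ only in the diagonal of $Y$. Any separated space has this property.

\begin{theo}\label{main}
For $\fX$ as above, the following are equivalent:

(i) $\cT(\fX)$ has a categorical resolution;

(ii) $\fX\cong\widehat X_Y$, where $X$ is an algebraic space of finite type over $k$ which is separated along a closed subspace $Y$.

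If $\operatorname{char}k=0$, these conditions are also equivalent to:

(iii) $\cT(\fX)$ embeds into a smooth and proper DG category.
\end{theo}

We do not assume that $\fX$ is smooth or reduced, or that it is proper over a complete local ring. The case when $Y$ is a point already gives a homological characterization of algebraic singularities.

\begin{cor}\label{local}
Let $R$ be a complete Noetherian local $k$-algebra with residue field $k$, and let $K$ be the Koszul complex on a system of generators of its maximal ideal. Then $R$ is the completion of a finitely generated $k$-algebra at a maximal ideal if and only if $\Perf(\bR\End_R(K))$ has a categorical resolution.
\end{cor}

Condition (i) passes to full subcategories. This has a consequence in which no categories appear.

\begin{cor}\label{descent}
Let $f:\fX'\to\fX$ be a proper adic morphism with $\bR f_*\cO_{\fX'}=\cO_{\fX}$. If $\fX'$ satisfies condition (ii) of Theorem \ref{main}, then so does $\fX$.
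\end{cor}

We now compare with earlier work. If $X$ is a separated scheme, then (ii)$\Rightarrow$(i) follows from a theorem of Lunts \cite{Lu}, and (ii)$\Rightarrow$(iii) from a theorem of Kuznetsov and Lunts \cite{KL}. Orlov \cite{Or} asked whether every proper DG algebra has a proper resolution. Efimov \cite{Ef2} gave a counterexample, using an obstruction from cyclic homology. Theorem \ref{main} decides the question for every formal scheme as above in characteristic zero. In positive characteristic we do not prove that the resolution can be made proper.

The main implication is (i)$\Rightarrow$(ii). Its closest predecessor is the theorem of To\"en and Vaqui\'e \cite{TV2} that a compact complex manifold with a saturated derived category is an algebraic space. From there we take the idea of recovering a space from the moduli of its points, viewed as $A$-modules. Their argument does not apply here, for two reasons. The skyscraper sheaf of a singular point is not an object of $\cT(\fX)$. Also, a smooth DG algebra need not be of finite type, so the algebraic moduli stack of \cite{TV1} is not available.

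Instead we use perfect complexes which agree with a skyscraper sheaf in the top degrees. The local rings of $\fX$ are only retracts of their deformation spaces. We show that this suffices to produce algebraic charts, by the Conrad--de Jong form of Artin approximation. It then remains to glue the charts, and the difficulty is that the transition correspondences might generate an infinite equivalence relation. We exclude this by constructing an invariant algebraic incidence scheme.

For the converse we combine flattening \cite{RG}, the induction behind cubical hyperresolutions \cite{GNPP}, and the thickened blow-up squares and Auslander algebras of \cite{KL}.

Here is the plan of the paper. Section \ref{prelim} collects the facts we use. In Section \ref{charts} we construct algebraic charts, and in Section \ref{gluing} we glue them, proving (i)$\Rightarrow$(ii). In Section \ref{converse} we construct resolutions. Section \ref{appl} contains the proofs of the corollaries and an example.

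\section{Preliminaries}\label{prelim}

All triangulated categories and functors are enhanced. Gradings are cohomological, and tensor products and restrictions of complexes are derived. The letter $B$ denotes a commutative $k$-algebra.

\subsection{DG algebras}
A DG algebra $A$ is smooth if it is perfect as a bimodule over itself. We use the following standard facts, see \cite{TV1}.
\begin{itemize}
\item[(D1)] The functor $\Perf(-)$ commutes with filtered colimits of DG algebras.
\item[(D2)] Every DG algebra is quasi-isomorphic to a filtered colimit of finite cell DG algebras. A finite cell DG algebra $A_0$ is smooth. If $B=\varinjlim B_\alpha$, then each $A_0\otimes B$-module which is perfect over $B$ comes from an $A_0\otimes B_\alpha$-module which is perfect over $B_\alpha$.
\item[(D3)] If $A$ is smooth, then each $A\otimes B$-module which is perfect over $B$ is perfect over $A\otimes B$.
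\end{itemize}
By (D3), the functor $i$ of Definition \ref{def_res} takes values in $\Perf(A)$.

\subsection{Torsion complexes}
Denote by $Y$ the reduced scheme of $\fX$, by $I$ its ideal, and by $X_m$ the subscheme defined by $I^m$. For $B$ finitely generated, put $\fX_B=\fX\times\Spec B$. Let $D_t(\fX_B)$ be the derived category of complexes with quasi-coherent torsion cohomology. It has a compact generator, and its compact objects are the torsion perfect complexes \cite{AJPV}; we denote their category by $\cT(\fX_B)$. Moreover, $D_t(\fX_B)$ is the category of $B$-modules in $D_t(\fX)$.

Therefore a categorical resolution of $\cT(\fX)$ extends to $B$-linear full and faithful functors
\begin{equation}
i:D_t(\fX_B)\to D(A\otimes B).
\end{equation}
They commute with colimits and with base change in $B$. The category $\cT(\fX_B)$ is classically generated by objects pulled back from $\fX$, so $i$ takes it to modules which are perfect over $B$.

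\subsection{Approximation}
Let $(R,\m)$ be a complete Noetherian local $k$-algebra with residue field $k$. The next theorem is due to Conrad and de Jong \cite{CdJ}, and refines Artin's approximation theorem. For this formulation see \cite[Tags 07XB, 07VE, 07VF]{St}.

\begin{theo}\label{approx}
1) Let $F$ be a functor from commutative $k$-algebras to sets, such that $\varinjlim F(B_\alpha)\to F(\varinjlim B_\alpha)$ is surjective for all filtered systems. Let $x\in F(R)$ and $\ell\geq 1$. Then there exist a finitely generated $k$-algebra $B$, a maximal ideal $\n\subset B$, an element $x'\in F(B)$, and an isomorphism $\theta:R/\m^\ell\to B/\n^\ell$ identifying the images of $x$ and $x'$, such that $R$ and $B_\n$ have the same Hilbert function.

2) Let $R^a\to R^b\to R$ be an exact sequence. If $\ell$ is large enough, then for each complex $R^a\to R^b\to R$ congruent to it modulo $\m^\ell$, the cokernels of the two last maps have the same Hilbert function.
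\end{theo}

\section{Approximate points and algebraic charts}\label{charts}

In this section and the next one, we fix a categorical resolution $(A,i)$ of $\cT(\fX)$. For a perfect complex $\cE$ we write $\cE^+=\cE$ and $\cE^-=\cE^\vee$. The letter $\epsilon$ stands for one of the two signs.

\subsection{Approximate graphs}

\begin{defi}
Let $B$ be finitely generated, let $f:\Spec B\to\fX$ be a morphism, and let $n\geq 0$. An $n$-graph of $f$ is an object $\cE\in\cT(\fX_B)$, set-theoretically supported on the graph of $f$, such that $\tau_{\geq -n}\cE$ is an invertible sheaf on this graph, placed in degree $0$.
\end{defi}

The graph is flat over $B$, so this notion is stable under base change. The object $\cE$ determines $f$.

Let $\Spf R_0\subset\fX$ be an affine open subset. Choose generators $a_1,\dots,a_e$ of the kernel $\fa$ of $R_0\widehat\otimes R_0\to R_0$. For each $n$ there is a perfect $R_0\widehat\otimes R_0$-complex $\cK$ such that
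\begin{equation}\label{kernel}
\operatorname{Supp}\cK\subset V(\fa),\qquad \tau_{\geq -n}\cK\cong R_0.
\end{equation}
Indeed, for $n=0$ take the Koszul complex $K(a_1,\dots,a_e)$. To pass from $n$ to $n+1$, note that $H^{-n-1}(\cK)$ is finitely generated, and that each of its elements is hit by a morphism $K(a_1^q,\dots,a_e^q)[n+1]\to\cK$ with $q\gg0$. Take the cone of a finite sum of such morphisms.

Restricting the second variable to $\Spec R_0/I^m$ and extending by zero, we get compatible $n$-graphs $\cK_m$ of the inclusions $\Spec R_0/I^m\to\fX$.

\begin{lemma}\label{lifting}
Let $B\to B_0$ be a surjection of finitely generated algebras with nilpotent kernel. Let $\cE_0$ be an $n$-graph of a morphism $f_0:\Spec B_0\to\Spf R_0\subset\fX$, where $n\geq1$. Suppose that $M\in D(A\otimes B)$ and $M\otimes_BB_0\cong i(\cE_0^\epsilon)$. Then $M\cong i(\cE^\epsilon)$, where $\cE$ is an $n$-graph of a morphism $f$ extending $f_0$. The morphism $f$ depends only on the isomorphism class of $M$.
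\end{lemma}

\begin{proof}
The module $M$ has a finite filtration with subquotients of the form $i(\cE_0^\epsilon)\otimes_{B_0}W$, where $W$ is a $B_0$-module. Hence $M$ lies in the essential image of $i$. Perfectness can be checked modulo a nilpotent ideal. Therefore $M\cong i(\cE^\epsilon)$ for an object $\cE\in\cT(\fX_B)$ lifting $\cE_0$, and $\cE$ is unique up to isomorphism.

The support of $\cE$ is finite over $\Spec B$. So we may regard $\cE$ as a complex of $R_0\otimes B$-modules which is perfect over $B$. Its fibre at any closed point of $\Spec B$ has one-dimensional $H^0$, and no other cohomology in degrees $\geq -n$. Locally on $\Spec B$ it is thus represented by a complex of free modules which has rank one in degree $0$ and vanishes in the other degrees $\geq-n$. Since $n\geq1$, it follows that $\tau_{\geq-n}\cE$ is an invertible $B$-module. The action of $R_0$ on this module is a continuous homomorphism $R_0\to B$, which is the required $f$.
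\end{proof}

\begin{lemma}\label{amplitude}
There is a constant $c\geq0$ with the following property. If $E\in D_t(\fX)$ is supported at one closed point and has cohomology in degrees $\leq0$, then $i(E)$ has cohomology in degrees $\leq c$.
\end{lemma}

\begin{proof}
It suffices to treat the points $y$ of one affine open subset $\Spf R_0$. Take the Koszul complex for $\cK$. The complex $i(\cK_1)$ is perfect over $R_0/I$, so all its fibres lie in degrees $\leq c_0$ for some $c_0$. Its fibre at $y$ is $i(K(x))$, where $x=(x_1,\dots,x_e)$ generates the maximal ideal of $y$.

Each Koszul complex $K(x^q)=K(x_1^q,\dots,x_e^q)$ is an iterated extension of copies of $K(x)$, and $\bR\Gamma_y(R_0)=\hocolim_qK(x^q)[-e]$. Thus the functor $i\circ\bR\Gamma_y:D(R_0)\to D(A)$ takes $R_0$ to $D^{\leq c_0+e}$. It commutes with colimits, so it takes all of $D^{\leq0}(R_0)$ there.
\end{proof}

\subsection{Charts}

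\begin{defi}\label{chart}
Let $A_0\to A$ be a morphism from a finite cell DG algebra, and let $n\geq1$. A chart of type $(A_0,n,\epsilon)$ consists of:

1) an affine $k$-scheme $Z$ of finite type and a closed subscheme $Y_Z$, with infinitesimal neighbourhoods $Z_m$ and completion $\widehat Z$;

2) a morphism $\rho:\widehat Z\to\fX$ such that $\rho^{-1}(X_m)=Z_m$ is \'etale over $X_m$ for all $m$, and a compatible system of $n$-graphs $\cE_m$ of the morphisms $\rho|_{Z_m}$;

3) an object $M\in\Perf(A\otimes\cO(Z))$, with compatible isomorphisms $M|_{Z_m}\cong i(\cE_m^\epsilon)$;

4) an object $N\in D(A_0\otimes\cO(Z))$ which is perfect over $\cO(Z)$, with compatible isomorphisms $N|_{Z_m}\cong i(\cE_m^\epsilon)$ of $A_0\otimes\cO(Z_m)$-modules.
\end{defi}

The module $M$ need not be perfect over $\cO(Z)$, and $N$ need not be an $A$-module.

\begin{prop}\label{charts_exist}
For each $(A_0,n,\epsilon)$ there exists a chart with $\rho$ surjective.
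\end{prop}

\begin{proof}
Finite disjoint unions of charts are charts, and \'etale morphisms are open. So it suffices to find a chart whose image contains a given closed point $y\in\Spf R_0\subset\fX$. Let $(R,\m)$ be the completion of $R_0$ at $y$.

Choose $\cK$ as in \eqref{kernel}, and put $M_0=\holim_m i(\cK_m^\epsilon)$. This is an $A\otimes R_0$-module. As the limit of a compatible system of perfect complexes, it is perfect over $R_0$, and its reduction modulo $I^m$ is $i(\cK_m^\epsilon)$. By (D3), it is perfect over $A\otimes R_0$.

Let $F(B)$ be the set of isomorphism classes of the following data:
\begin{itemize}
\item[(a)] an object $M\in\Perf(A\otimes B)$;
\item[(b)] a complex $B^a\to B^b\to B$; we denote by $J$ the image of its last map;
\item[(c)] a homomorphism $f_0^*:R_0/I\to B/J$, and an isomorphism $M\otimes_BB/J\cong M_0\otimes_{R_0}B/J$;
\item[(d)] an $A_0\otimes B$-module $N$ which is perfect over $B$, and a morphism $N\to M$ of $A_0\otimes B$-modules which becomes an isomorphism over $B/J$.
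\end{itemize}
This functor satisfies the assumption of Theorem \ref{approx}. Indeed, (a)--(c) descend to a finite stage of any filtered colimit by (D1). The module $N$ descends by (D2). The morphism $N\to M$ descends because $N$ is compact, by (D3). Over $B/J$ it is a morphism of perfect complexes, by (c), so it is invertible over $B/J$ at a finite stage.

Define $x\in F(R)$ by taking $M=N=M_0\otimes_{R_0}R$, an exact sequence $R^a\to R^b\to R$ with $J=IR$, and the tautological morphisms. This fixes $a$ and $b$. Apply Theorem \ref{approx} 1), with $\ell\geq2$ so large that part 2) holds for our exact sequence. We obtain $B$, $\n$, $\theta$ and data (a)--(d) over $B$. Put $Z=\Spec B$ and $Y_Z=V(J)$; note that $\n\in Y_Z$.

By (c) and Lemma \ref{lifting}, we have $M|_{Z_m}\cong i(\cE_m^\epsilon)$, where $\cE_m$ are compatible $n$-graphs of a morphism $\rho:\widehat Z\to\Spf R_0$ extending $f_0$. The morphism $N\to M$ is an isomorphism on $Z_1$, hence on each $Z_m$. It remains to check condition 2) of Definition \ref{chart} after shrinking $Z$ around $\n$.

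By the last statement of Lemma \ref{lifting}, applied over $B/\n^\ell$, the morphism $\rho$ takes $\n$ to $y$, and the homomorphism
\begin{equation}
\rho^*:R\to\widehat B_\n
\end{equation}
reduces to $\theta$. Since $\ell\geq2$, it is surjective. The two rings have the same Hilbert function, so $\rho^*$ is an isomorphism. We use it to identify them.

We have $IR\subset JR$, because $f_0$ takes values in $Y$. The complex (b) is congruent modulo $\m^\ell$ to the original exact sequence. By Theorem \ref{approx} 2), the rings $R/IR$ and $R/JR$ have the same Hilbert function. Therefore $IR=JR$.

After shrinking $Z$, we may thus assume that $I$ generates $J/J^2$, and that $f_0:Y_Z\to Y$ is \'etale. Then $\rho^{-1}(X_m)=Z_m$. The surjection
\begin{equation}
f_0^*\Big(\bigoplus_jI^j/I^{j+1}\Big)\to\bigoplus_jJ^j/J^{j+1}
\end{equation}
of finitely generated $B/J$-algebras is bijective at $\n$. Its kernel is a finitely generated ideal, so it is bijective after one more shrinking. By the local criterion of flatness, all the morphisms $Z_m\to X_m$ are now flat, hence \'etale.
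\end{proof}

\section{Construction of the algebraic space}\label{gluing}

\subsection{The incidence scheme}
We choose two surjective charts, in the following order.

First take a chart $S$ of type $(k,1,-)$. Denote its $1$-graphs by $\cE'_m$, and its perfect $A\otimes\cO(S)$-module by $L$. By (D1) and (D2), there is a finite cell DG algebra $A_0\to A$ such that
\begin{equation}
L\cong L_0\otimes_{A_0}A,\qquad L_0\in\Perf(A_0\otimes\cO(S)).
\end{equation}
For an $A_0$-module $W$ put
\begin{equation}
\Phi(W)=\bR\Hom_{A_0\otimes\cO(S)}(L_0,\cO(S)\otimes W).
\end{equation}
Since $L_0$ is perfect, the functor $\Phi$ commutes with colimits, and it takes $D^{\leq0}$ to $D^{\leq c'}$ for some $c'\geq0$.

Next take a chart $Z$ of type $(A_0,n,+)$, where $n=c+c'+1$ and $c$ is given by Lemma \ref{amplitude}. Denote its data by $\cE_m$ and $N$. Then
\begin{equation}
\cH=\Phi(N)
\end{equation}
is a perfect complex on $S\times Z$. Let $O\subset S\times Z$ be the open subset on which $H^j(\cH)=0$ for $j>0$ and $H^0(\cH)$ is locally generated by one element. Let $\Gamma\subset O$ be the closed subscheme defined by the zeroth Fitting ideal of $H^0(\cH)$.

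\begin{lemma}\label{incidence}
The open subset $O$ contains $Y_S\times Y_Z$. The completion of $\Gamma$ along $\Gamma_Y:=\Gamma\cap(Y_S\times Y_Z)$ equals $\widehat S\times_\fX\widehat Z$. In particular, both projections $\Gamma\to S$ and $\Gamma\to Z$ are \'etale along $\Gamma_Y$.
\end{lemma}

\begin{proof}
Put $B=\cO(S_m\times Z_m)$, and pull all objects back to $B$. By adjunction, and because $i$ is full and faithful,
\begin{equation}
\cH\otimes B\cong\bR\Hom_{A\otimes B}\big(i(\cE_m'^{\,\vee}),i(\cE_m)\big)\cong\bR\Gamma(\fX_B,\cE'_m\otimes\cE_m).
\end{equation}
The complex $\cE_m'\otimes\cE_m$ lies in degrees $\leq0$, and its support is finite over $\Spec B$. Its $H^0$ is an invertible sheaf on the intersection of the two graphs. Hence $\cH\otimes B$ lies in degrees $\leq0$, and its $H^0$ is an invertible sheaf on $S_m\times_\fX Z_m$.

Since $\cH$ is perfect, it therefore lies in degrees $\leq0$ near $Y_S\times Y_Z$, and there $H^0$ commutes with base change. This gives the first two statements. The last one follows by comparing complete local rings.
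\end{proof}

Let $\Gamma^\circ\subset\Gamma$ be the open subscheme on which both projections are \'etale. The scheme $\Gamma_Y$ is \'etale over $Y_S$ and over $Y_Z$. Hence it is open and closed in the preimage of each of them in $\Gamma^\circ$. Removing the rest of these two preimages, we get an open subscheme $\Gamma'\subset\Gamma^\circ$ in which both of them equal $\Gamma_Y$. We obtain an \'etale correspondence
\begin{equation}
s,t:C'=\Gamma'\times_S\Gamma'\rightrightarrows Z.
\end{equation}
It satisfies $s^{-1}(Y_Z)=t^{-1}(Y_Z)=:Y_C$, and its completion along $Y_C$ is
\begin{equation}\label{Chat}
\widehat C=\widehat Z\times_\fX\widehat S\times_\fX\widehat Z.
\end{equation}

The point of the next lemma is that it holds over all of $S$, and not only near $Y_S$.

\begin{lemma}\label{invariance}
There is an open neighbourhood $C\subset C'$ of $Y_C$ such that
\begin{equation}
(1\times s)^{-1}(\Gamma^\circ)=(1\times t)^{-1}(\Gamma^\circ)
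\end{equation}
as subschemes of $S\times C$.
\end{lemma}

\begin{proof}
Let $r\in Y_C$ be a closed point. Let $B$ be the complete local ring of $C'$ at $r$, and let $B_j$ be its quotients by the powers of the maximal ideal. By \eqref{Chat}, the morphisms $\rho s$ and $\rho t$ agree on $\Spec B_j$; call this morphism $g_j$.

The pullbacks of $\cE_j$ to $B_j$ along $s$ and along $t$ are both $n$-graphs of $g_j$. Choose compatible generators of their zeroth cohomology. Then both towers map to the tower of structure sheaves of the graphs of the $g_j$. The fibres of these maps are supported at one closed point and lie in degrees $\leq-n-1$.

Apply $i$, and take the homotopy limit over $j$. Since $N$ is perfect over $\cO(Z)$, we obtain morphisms of $A_0\otimes B$-modules
\begin{equation}
s^*N\otimes B\longrightarrow W\longleftarrow t^*N\otimes B.
\end{equation}
By Lemma \ref{amplitude}, their fibres lie in degrees $\leq c-n$; one degree is lost to $\varprojlim^1$. After applying $\Phi$, the fibres lie in degrees $\leq c+c'-n=-1$. Therefore we have isomorphisms of $\cO(S)\otimes B$-modules
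\begin{equation}
H^j\big((1\times s)^*\cH\big)\otimes B\cong H^j\big((1\times t)^*\cH\big)\otimes B,\qquad j\geq0.
\end{equation}

The ring $\cO(S)\otimes B$ is faithfully flat over $\cO(S)\otimes\cO_{C',r}$. So the Fitting ideals of the corresponding sheaves agree over the latter ring. Only finitely many of these ideals are not the unit ideal, hence they agree on $S\times C_r$ for some open neighbourhood $C_r$ of $r$. Let $C$ be the union of all the $C_r$.

Both $O$ and $\Gamma$ are defined by the Fitting ideals of the sheaves $H^j(\cH)$, $j\geq0$. Thus $\Gamma$ has the same preimage $\Gamma_C\subset S\times C$ under the two maps. Since $s$ and $t$ are \'etale, each of the two preimages of $\Gamma^\circ$ is the locus where $\Gamma_C$ is \'etale over $S$ and over $C$.
\end{proof}

\subsection{The quotient}

\begin{proof}[Proof of Theorem \ref{main}, (i)$\Rightarrow$(ii)]
Let $Z^\circ\subset Z$ be the image of $\Gamma^\circ$. It is open, and it contains $Y_Z$ and the images of $s$ and $t$. Define $X$ to be the coequalizer of $C\rightrightarrows Z^\circ$ in fppf sheaves.

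\emph{Step 1: $X$ is an algebraic space.} Let $\overline\Gamma\subset S\times X$ be the image of $\Gamma^\circ$. By Lemma \ref{invariance},
\begin{equation}\label{saturated}
\overline\Gamma\times_XZ^\circ=\Gamma^\circ.
\end{equation}
Colimits of sheaves are stable under base change. Hence $\overline\Gamma$ is the coequalizer of the two maps $(1\times s)^{-1}(\Gamma^\circ)\rightrightarrows\Gamma^\circ$.

These are $S$-morphisms between \'etale $S$-schemes. Sheaves on the small \'etale site of $S$ are the same as algebraic spaces \'etale over $S$, and pullback to the big site preserves colimits. Therefore $\overline\Gamma$ is an algebraic space, \'etale over $S$.

By \eqref{saturated} and descent, the morphism $\overline\Gamma\to X$ is representable by algebraic spaces, \'etale and surjective. Hence $X$ is an algebraic space \cite[Tags 04SK, 04S6]{St}. The morphism $Z^\circ\to X$ is \'etale, because $\Gamma^\circ\to X$ is \'etale and $\Gamma^\circ\to Z^\circ$ is an \'etale covering.

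\emph{Step 2: the completion.} Since $s^{-1}(Y_Z)=t^{-1}(Y_Z)$, the subscheme $Y_Z$ is the preimage of a closed subspace of $X$. By base change, the completion of $X$ along this subspace is the coequalizer of $\widehat C\rightrightarrows\widehat Z$. Both $\widehat S$ and $\widehat Z$ are \'etale coverings of $\fX$, so by \eqref{Chat} this coequalizer is $\fX$. In particular, we may identify the closed subspace with $Y$.

\emph{Step 3: separation along $Y$.} The pullback of the diagonal of $X$ along the \'etale covering $\Gamma^\circ\times Z^\circ\to X\times X$ is $\Gamma^\circ\times_XZ^\circ$. By \eqref{saturated}, its inclusion factors as
\begin{equation}\label{factor}
\Gamma^\circ\times_XZ^\circ\longrightarrow\Gamma^\circ\times_S\Gamma^\circ\longrightarrow\Gamma^\circ\times Z^\circ,
\end{equation}
where the first arrow is $((w,z),z')\mapsto((w,z),(w,z'))$. This arrow is a monomorphism between spaces \'etale over $\Gamma^\circ$, hence an open immersion. The second arrow is an immersion. Thus the diagonal of $X$ is an immersion. It is quasi-compact because $X\times X$ is locally Noetherian, so $X$ is quasi-separated and of finite type.

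Suppose that a closed point $(y_1,y_2)\in Y\times Y$ lies in the closure of the diagonal. Lift it to $((w,z_1),z_2)\in\Gamma_Y\times Y_Z$. \'Etale morphisms are open, so the lift lies in the closure of $\Gamma^\circ\times_XZ^\circ$. By \eqref{factor}, the point $(w,z_2)$ lies in the closure of $\Gamma$. It also lies in $O$, hence in $\Gamma_Y$. Lemma \ref{incidence} now gives $y_2=\rho(w)=y_1$.
\end{proof}

\section{Construction of categorical resolutions}\label{converse}

In this section $X$ is an algebraic space of finite type, separated along a proper closed subscheme $Y$. We first resolve $X$ by a finite diagram of spaces which are \'etale over projective schemes. Then we glue the corresponding categories. For $\pi:E\to X$ proper we write $\cO[E]=\bR\pi_*\cO_E$. The diagonal of such an $E$ is again an immersion.

\subsection{Blow-ups}
We use three facts about a Noetherian algebraic space $E$.
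\begin{itemize}
\item[(B1)] A composition of two blow-ups is a blow-up. Its centre is supported on the union of the first centre and the image of the second \cite[5.1.4]{RG}.
\item[(B2)] Let $U\subset E$ be open and $f_1,\dots,f_r\in\cO(U)$. Then the morphism $(1:f_1:\dots:f_r):U\to\mathbb P^r$ extends to a blow-up of $E$ with centre supported on $E\setminus U$.
\item[(B3)] Let $\pi:V\to E$ be the blow-up of an ideal $\fb$, and let $\fc$ be any coherent ideal. Then $\fc\fb^q\to\bR\pi_*(\fc\fb^q\cO_V)$ is an isomorphism for $q\gg0$.
\end{itemize}
For (B2), choose an ideal $\fa$ with zero set $E\setminus U$ such that each $f_j$ extends to a map $\fa\to\cO_E$, and blow up $\fa\cdot(\fa+\sum f_j\fa)$. Statement (B3) is Serre's theorem for the graded module $\bigoplus_q\fc\fb^q$ over the Rees algebra.

\begin{defi}
A model is an \'etale morphism $e:V\to P$ of finite type, where $P$ is a projective scheme and $e$ is an isomorphism over a schematically dense open subset of $P$. If $\operatorname{char}k=0$, we also require $P_{red}$ to be smooth.
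\end{defi}

\begin{lemma}\label{model}
Let $W$ be an irreducible algebraic space, proper over $X$, with a morphism to a projective scheme $Q$. Then there exist a blow-up $V\to W$ with nowhere dense centre, and a model $V\to P$ over $Q$.
\end{lemma}

\begin{proof}
Choose a dense affine open subscheme $U\subset W$. By (B2), after a blow-up we may assume that $U$ is schematically dense, and that an immersion $U\to\mathbb P^r\times Q$ over $Q$ extends to $W$. Let $P_1$ be the schematic closure of $U$ in $\mathbb P^r\times Q$. The image of $W\setminus U$ in $P_1$ has smaller dimension. So $W\to P_1$ is an isomorphism over a dense open subset.

By the flattening theorem \cite[5.7.9]{RG}, there is a blow-up $P\to P_1$ with nowhere dense centre such that the strict transform $V$ of $W$ is flat over $P$. Further blow-ups preserve this property. So we may assume that $V\to P$ is an isomorphism over a schematically dense open subset. In characteristic zero we may also assume that $P_{red}$ is smooth, by Hironaka's theorem.

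The space $V\times_PV$ is flat over $P$, so the diagonal $V\to V\times_PV$ has schematically dense image. It is an immersion, hence an open immersion. Thus $V\to P$ is flat and unramified.
\end{proof}

In the next proposition a diagram indexed by a poset has arrows $E_\lambda\to E_\mu$ for $\lambda\leq\mu$. We need the statement only for $\Lambda$ a point, but the induction requires the general case.

\begin{prop}\label{hyper}
Let $\Lambda$ be a finite poset, and let $E_\bullet$ be a $\Lambda$-diagram of algebraic spaces proper over $X$. Let $E_\bullet\to Q_\bullet$ be a morphism to a diagram of projective schemes. Then there exist a finite poset $\Theta$, a $\Lambda\times\Theta$-diagram of models $V_{\lambda,a}\to P_{\lambda,a}$ with $V_{\lambda,a}$ proper over $X$, and compatible morphisms from these models to $E_\lambda\to Q_\lambda$, such that
\begin{equation}\label{acyclic}
\cO[E_\lambda]\xrightarrow{\ \sim\ }\holim_{a\in\Theta^{op}}\cO[V_{\lambda,a}]\qquad\text{for all }\lambda.
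\end{equation}
\end{prop}

\begin{proof}
We use induction on $d=\max\dim E_\lambda$, simultaneously for all $\Lambda$. If all the $E_\lambda$ are empty, take $\Theta=\emptyset$.

\emph{Step 1.} Let $\Xi_\mu\subset E_\mu$ be the finite set of images of the generic points of $d$-dimensional components of the spaces $E_\lambda$, $\lambda\leq\mu$. To each $\xi\in\Xi_\mu$ we attach an irreducible space $W_\xi$ over $E_\mu$.

Apply (B2) to a function which takes distinct constant values near the generic points of the $d$-dimensional components of $E_\mu$. This gives a blow-up of $E_\mu$, with centre of dimension $<d$, which is a disjoint union of irreducible spaces, one for each such component. These are the $W_\xi$ with $\dim\overline\xi=d$.

For $\dim\overline\xi<d$, let $W_\xi\subset E_\mu$ be a closed subspace with support $\overline\xi$. Going upwards in $\Lambda$, we choose it so thick that $W_{\xi'}\to E_\mu$ factors through it whenever $\xi'\in\Xi_\lambda$, $\lambda<\mu$, maps to $\xi$.

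\emph{Step 2.} Going downwards in $\Lambda$, we choose blow-ups $V_\xi\to W_\xi$ with nowhere dense centres, and models $V_\xi\to P_\xi$. Let $\xi\in\Xi_\lambda$, and let $\xi'$ run through its images in the sets $\Xi_\mu$, $\mu>\lambda$.

By (B1), $V_{\xi'}$ is a component of a blow-up of $E_\mu$ or of a closed subspace of $E_\mu$, and the centre does not contain $\xi'$. First blow up the product of the pullbacks of these ideals to $W_\xi$. The result maps to all the $V_{\xi'}$. Then apply Lemma \ref{model}, with $Q=Q_\lambda\times\prod P_{\xi'}$.

Put $V_\mu=\coprod_{\xi\in\Xi_\mu}V_\xi$ and $P_\mu=\coprod_{\xi\in\Xi_\mu}P_\xi$. The $V_\mu$ form a diagram, by the universal property of blow-ups. So do the $P_\mu$, because models are schematically dominant.

\emph{Step 3.} The $d$-dimensional part of $V_\mu$ is the blow-up of an ideal $\fb_\mu$ on $E_\mu$ with zero set of dimension $<d$. Going upwards, put
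\begin{equation}
G_\mu=V(\fc_\mu\fb_\mu^{q})\subset E_\mu,\qquad F_\mu=V_\mu\times_{E_\mu}G_\mu.
\end{equation}
Here $V(\fc_\mu)$ is a closed subspace of dimension $<d$ which receives all the $G_\lambda$ with $\lambda<\mu$, and all the $W_\xi$, $\xi\in\Xi_\mu$, of dimension $<d$. The exponent $q$ depends on $\mu$ and is chosen as in (B3).

Then $F_\bullet$ and $G_\bullet$ are diagrams of spaces of dimension $<d$. The components of $V_\mu$ of dimension $<d$ are contained in $F_\mu$. So (B3) gives an isomorphism with the homotopy fibre product:
\begin{equation}\label{square}
\cO[E_\mu]\cong\cO[V_\mu]\times_{\cO[F_\mu]}\cO[G_\mu].
\end{equation}

\emph{Step 4.} Regard $F_\bullet\to G_\bullet$ as a diagram indexed by $\Lambda\times\{0<1\}$, with a morphism to $P_\bullet\to Q_\bullet$. The inductive hypothesis gives a poset $\Theta'$ and a diagram of models indexed by $\Lambda\times\{0<1\}\times\Theta'$.

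Let $\Theta$ be obtained from $\{0<1\}\times\Theta'$ by adding an element $\infty$, which is greater than exactly the elements of $\{0\}\times\Theta'$. At $(\lambda,\infty)$ place the model $V_\lambda\to P_\lambda$. The homotopy limit over $\Theta^{op}$ is the right hand side of \eqref{square}, which proves \eqref{acyclic}.
\end{proof}

\subsection{Gluing of categories}
Let $\Theta$ be a finite poset. Consider a diagram of cocomplete DG categories $\cD_a$, with colimit-preserving functors $\phi_{ab}:\cD_b\to\cD_a$ for $a\leq b$. An object of its lax limit is a family $N_a\in\cD_a$ with coherent morphisms $\phi_{ab}N_b\to N_a$. The complexes of morphisms are homotopy limits over the twisted arrow category:
\begin{equation}\label{laxhom}
\bR\Hom(N,N')=\holim_{a\leq b}\bR\Hom(\phi_{ab}N_b,N'_a).
\end{equation}
The following lemma is a version of the gluing results of \cite{KL}.

\begin{lemma}\label{lax}
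Suppose that $\cD_a=D(A_a)$ with $A_a$ smooth, and that each $\phi_{ab}$ has a left adjoint $\psi_{ab}$. Then the lax limit is equivalent to $D(A)$ for a smooth DG algebra $A$. The underlying complex of the module corresponding to $N$ is $\bigoplus_aN_a$. If all the $A_a$ are proper, then so is $A$.
\end{lemma}

\begin{proof}
Evaluation at $b$ has a left adjoint $L_b$. Here $(L_bG)_a=\phi_{ab}G$ for $a\leq b$, and $(L_bG)_a=0$ otherwise. Thus $\bigoplus_bL_bA_b$ is a compact generator. Let $A$ be its endomorphism algebra. As a bimodule over $A'=\prod A_a$, it is $A'\oplus\Omega$, where
\begin{equation}
\Omega=\bigoplus_{a<b}\bR\Hom_{A_b}(\psi_{ab}A_a,A_b).
\end{equation}

The functors $\psi_{ab}$ preserve compact objects, so $\Omega$ is perfect as a left $A'$-module. This implies the statement about properness. The tensor powers $\Omega^j$ over $A'$ are also perfect as left modules. Hence they are perfect as bimodules, because $A'$ is smooth. They vanish for $j\geq|\Theta|$.

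The reduced bar resolution of $A$ relative to $A'$ is therefore a finite resolution by the perfect bimodules $A\otimes_{A'}\Omega^j\otimes_{A'}A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, (ii)$\Rightarrow$(i) and (ii)$\Rightarrow$(iii)]
Apply Proposition \ref{hyper} to $X\to\Spec k$. We obtain a diagram of models $e_a:V_a\to P_a$, $a\in\Theta$, with proper morphisms $\pi_a:V_a\to X$. Put $Y_a=\pi_a^{-1}(Y)$.

We claim that $e_a$ is injective on $Y_a$. Let $v_1,v_2\in Y_a$ be closed points with the same image. The diagonal is dense in $V_a\times_{P_a}V_a$, so $(v_1,v_2)$ lies in its closure. As $X$ is separated along $Y$, we get $\pi_a(v_1)=\pi_a(v_2)$. Thus $(v_1,v_2)$ lies in the locally closed subspace $V_a\times_XV_a$ of $V_a\times V_a$. The diagonal is closed in this subspace, so $v_1=v_2$.

The morphism $Y_a\to P_a$ is also proper and unramified, hence a closed immersion. In particular, $Y_a$ is open and closed in the preimage of its image. Let $M\in\Perf_{Y_a}(V_a)$. By \'etale excision, $e_{a*}M$ is perfect, and the cone of $e_a^*e_{a*}M\to M$ has support disjoint from $Y_a$.

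Denote by $D(V_\bullet)$ and $D(P_\bullet)$ the lax limits of the quasi-coherent derived categories along the pullback functors. The functor
\begin{equation}
\pi^*:\Perf_Y(X)\to D(V_\bullet)
\end{equation}
is full and faithful, by \eqref{acyclic} and the projection formula. The functor $e^*:D(P_\bullet)\to D(V_\bullet)$ has a right adjoint $e_*$, computed termwise.

For $M,M'\in\Perf_Y(X)$, the terms of the cone of $e^*e_*\pi^*M\to\pi^*M$ have supports disjoint from the preimages of $Y$. By \eqref{laxhom}, this cone is left orthogonal to $\pi^*M'$. Therefore $e_*\pi^*$ is full and faithful on $\Perf_Y(X)$. Its values are termwise perfect.

It now suffices to find a diagram of categories $\cD_a=D(A_a)$ as in Lemma \ref{lax}, and a morphism of diagrams $\iota_a:D(P_a)\to\cD_a$, such that each $\iota_a$ restricts to a categorical resolution of $\Perf(P_a)$. Indeed, by \eqref{laxhom} and Lemma \ref{lax}, the functor $\iota e_*\pi^*$ is then a categorical resolution of $\Perf_Y(X)=\cT(\widehat X_Y)$. It is proper if all the $A_a$ are proper.

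In any characteristic, take $\cD_a=\operatorname{IndCoh}(P_a)$. The transition functors are $f^!$, with left adjoints $f_*$. These categories are smooth by \cite[Theorem 6.3]{Lu}. The functors $\iota_a=-\otimes\omega_{P_a}$, where $\omega_{P_a}$ is the dualizing complex, intertwine $f^*$ and $f^!$ \cite{Ga}. They are full and faithful on perfect complexes. For $G\in D^b_{coh}(P_a)$ and $M$ perfect, the complex
\begin{equation}
\bR\Hom(G,M\otimes\omega_{P_a})=\bR\Gamma\big(P_a,M\otimes\bR\mathcal{H}om(G,\omega_{P_a})\big)
\end{equation}
has finite-dimensional cohomology. This proves (i).

In characteristic zero, choose $r$ such that the $r$-th power of the nilradical of each $P_a$ vanishes. Take for $\cD_a$ the derived category of the sheaf of Auslander algebras of width $r$ attached to the nilradical \cite[Section 5]{KL}. These sheaves of algebras are functorial in $P_a$. So are the full and faithful functors $\iota_a$ given by their corner subalgebras $\cO_{P_a}$.

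Since $(P_a)_{red}$ is smooth and projective, $\cD_a$ is smooth and proper, by loc.\ cit. The pullback functors preserve compact objects, so they have left adjoints. This proves (iii).
\end{proof}

The implication (iii)$\Rightarrow$(i) is obvious, so the proof of Theorem \ref{main} is complete.

\section{Applications}\label{appl}

\begin{proof}[Proof of Corollary \ref{local}]
The Koszul complex classically generates $\cT(\Spf R)$, so this category is $\Perf(\bR\End_R(K))$. The complete local ring of an algebraic space at a closed point equals that of any affine \'etale neighbourhood. It remains to apply Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{descent}]
Since $f$ is adic, $f^*$ takes $\cT(\fX)$ to $\cT(\fX')$. It is full and faithful by the projection formula. So a categorical resolution of $\cT(\fX')$ restricts to one of $\cT(\fX)$, and we apply Theorem \ref{main} twice.
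\end{proof}

\begin{example}
Whitney \cite[\S14]{Wh} showed that the germ at the origin of the hypersurface
\begin{equation}
xy(y-x)\big(y-(3+t)x\big)\big(y-4e^tx\big)=0
\end{equation}
in $\mathbb C^3$ is not isomorphic to an algebraic germ. Formally isomorphic analytic germs are isomorphic \cite{Ar}, so its complete local ring $R$ is not algebraizable. By Corollary \ref{local}, the proper DG algebra $\bR\End_R(K)$ is not the derived endomorphism algebra of any module with finite-dimensional cohomology over any smooth DG algebra.
\end{example}

\end{document}
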